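\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title{A volume estimate for maps with integrable $n$-Laplacian and the regularity of $H$-systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the volume of a map from a closed $n$-manifold into Euclidean space by the $L^1$-norm of its $n$-Laplacian, with a constant which depends neither on the conformal class nor on the topology. From the local form of this estimate we deduce that, in every dimension, all $W^{1,n}$ weak solutions of the $H$-system with bounded $H$ are of class $C^{1,\beta}$.
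\end{abstract}
\noindent{\bf Math. Class. 35J92, 35B65, 53A10, 53A30, 49Q22}

\section*{Introduction}

Let $u$ be a function on a closed Riemann surface whose Laplacian is a finite measure. The Green function shows that $du$ need not be in $L^2$. Laurain and Rivi\`ere \cite{LR} proved the best substitute: the gradient of the Green function is bounded in $L^{2,\infty}$, uniformly on the moduli space. This norm is not conformally invariant, so their estimate is stated in a special atlas, and their constant depends on the genus.

The gap between $L^{2,\infty}$ and $L^2$, and between $L^{n,\infty}$ and $L^n$ in dimension $n$, is a basic difficulty of conformally invariant problems. The energy controls the right-hand side of the equation in $L^1$, but this $L^1$-norm does not control the energy in return. We show that it does control the volume. For $m\ge n\geq 2$ and a map $u$ from a Riemannian $n$-manifold into $\R^m$, we set
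$$\Delta_n u=\dv\left(|du|^{n-2}\nabla u\right),\qquad Ju=|\partial_1u\wedge\dots\wedge\partial_nu|,$$
where the derivatives are taken in an orthonormal frame.

\begin{thm}\label{t1}
There is a constant $C$, depending only on $n$ and $m$, such that for every closed Riemannian $n$-manifold $M$ and every $u\in W^{1,n}(M,\R^m)$ with $\Delta_nu\in L^1$,
\begin{equation}\label{vol}
\int_M Ju\le C\left(\int_M|\Delta_nu|\right)^{\frac n{n-1}}.
\end{equation}
Moreover, if $u$ and $v$ are functions on a closed surface $\Sigma$ whose Laplacians are measures, of total variations $\|\Delta u\|$ and $\|\Delta v\|$, then
\begin{equation}\label{surf}
\int_\Sigma|du\wedge dv|\le\frac18\,\|\Delta u\|\,\|\Delta v\|,
\end{equation}
and the constant $\frac18$ is optimal on every $\Sigma$.
\end{thm}

Both inequalities are conformally invariant and involve no chart. For instance, the Green function of any metric, in any genus, satisfies $\int_\Sigma|dG(\cdot,p)\wedge dG(\cdot,q)|\le\frac12$.

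Our main application concerns the $H$-system
\begin{equation}\label{H}
-\Delta_nu=n^{\frac n2}\,H(u)\,\partial_1u\times\dots\times\partial_nu,\qquad u\in W^{1,n}(\Omega,\R^{n+1}),\quad\Omega\subset\R^n,
\end{equation}
whose conformal solutions parametrize hypersurfaces of mean curvature $H$. For $n=2$, the continuity of weak solutions is due to Wente \cite{We} when $H$ is constant and to Bethuel \cite{Be} when $H$ is bounded and Lipschitz. Heinz conjectured that it is enough for $H$ to be bounded, and this was proved by Rivi\`ere \cite{Ri}.

For $n\ge3$, regularity was known for constant $H$ and for conformal solutions \cite{DF,MY}, under conditions on $H$ at infinity \cite{Wa,FKLV}, and for solutions which are assumed to lie in a space smaller than $W^{1,n}$ \cite{Ko,MPS,MS}. The general case is the subject of the survey \cite{SS}. As far as we know, it has remained open even for smooth $H$ with all derivatives bounded. We settle it under the hypothesis of Heinz.

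\begin{thm}\label{t2}
Let $n\ge2$, let $\Omega\subset\R^n$ be open and let $H:\R^{n+1}\to\R$ be a bounded Borel function. Then every weak solution $u\in W^{1,n}(\Omega,\R^{n+1})$ of \eqref{H} belongs to $C^{1,\beta}_{loc}(\Omega)$, where $\beta>0$ depends only on $n$. If $\Omega$ is a bounded Lipschitz domain and the trace of $u$ is continuous, then $u$ is continuous on $\overline\Omega$.
\end{thm}

We only use the inequality $|\Delta_nu|\le\Lambda\,Ju$, so the result holds in any codimension. H\"older continuity even holds for operators with bounded measurable coefficients, see theorem \ref{t3}.

To prove theorem \ref{t1}, we project $u$ onto $\R^n$ and test the equation with the gradient of a convex function of the projection. When this function is given by optimal transport, we get a bound in $L^{\frac n{n-1}}$ for the number of preimages. This number is an integer, so its integral, which is the volume, is bounded too. For the $H$-system, the exponent $\frac n{n-1}>1$ allows us to absorb the right-hand side on small balls. What remains is a bound for $Ju$ by a norm of $du$ {\it below} the critical exponent, and this leads to the decay of the energy. No change of gauge and no Hardy space is needed.

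The ingredients of theorem \ref{t1} have a history. For conformal immersions, \eqref{vol} is the isoperimetric inequality of Allard \cite{Al} and Michael--Simon \cite{MiS}. The transport argument is the one by which Serre \cite{Se} proved his determinant inequality for positive tensors with controlled divergence; here the tensor is the image of $|du|^{n-2}\,\nabla u^i\cdot\nabla u^j$ under the projected map. Projections were used for inequalities of Michael--Simon type by Castillon \cite{Ca} and, together with a determinant inequality, by De Philippis and Pigati \cite{DP}. When the Laplacians are sums of Dirac masses, \eqref{surf} is essentially the bound of Passare and Rullg{\aa}rd \cite{PR} for the area of an amoeba, as extended by Krichever \cite{Kr}. What we add is that this mechanism applies to the $n$-Laplacian of an arbitrary Sobolev map, with no conformality or stationarity assumption, and that it gives regularity.

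Theorem \ref{t1} is proved in section 2 and theorem \ref{t2} in section 3. The last section contains a compactness theorem and two estimates which are uniform on degenerating domains.

\section{Preliminaries}

Throughout, $n'=\frac n{n-1}$, $\omega_n$ is the volume of the unit ball of $\R^n$, and $(w)_E$ is the mean value of $w$ on $E$. The norm $|du|$ is the Hilbert--Schmidt norm, so that
\begin{equation}\label{had}
Ju\le n^{-\frac n2}|du|^n .
\end{equation}

\subsection{Weak solutions}

Let $M$ be a Riemannian $n$-manifold without boundary, for instance an open subset of $\R^n$, and let $u\in W^{1,n}_{loc}(M,\R^m)$. We consider systems
\begin{equation}\label{sys}
-\dv(a\nabla u^i)=f^i,\qquad i=1,\dots,m,
\end{equation}
in the sense of distributions. Here $f\in L^1_{loc}$, and $a$ is a measurable field of endomorphisms of $TM$, the same for all $i$, such that for some $L\ge1$
\begin{equation}\label{ell}
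a\xi\cdot\xi\ge|du|^{n-2}|\xi|^2,\qquad|a\xi|\le L|du|^{n-2}|\xi|\qquad\hbox{for all }\xi .
\end{equation}
When $n=2$ we read $|du|^{n-2}=1$. The $n$-Laplacian corresponds to $a=|du|^{n-2}\,\mathrm{Id}$.

Since $a\nabla u\in L^{n'}_{loc}$, every bounded $W^{1,n}$ map with compact support is an admissible test function. Indeed its mollifications converge in $W^{1,n}$, and boundedly almost everywhere.

\subsection{The area formula}

A Sobolev map is approximately differentiable almost everywhere. Hence there is a set $M_0\subset M$ of full measure which is a countable union of measurable sets on which $u$ is Lipschitz \cite[3.1.8]{Fe}. Let $v:M\to\R^n$ consist of $n$ components of $u$, and let $E\subset M$ be measurable. The area formula \cite[3.2.5]{Fe} gives, for every Borel function $\psi\ge0$,
\begin{equation}\label{area}
\int_E\psi(v)\,Jv=\int_{\R^n}\psi(y)N(y)\,dy,\qquad N(y)=\#\{x\in E\cap M_0\ |\ v(x)=y\}.
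\end{equation}
The continuity of $u$ is not required.

\subsection{Convex potentials}

Let $\rho$ be a bounded probability density with compact support in $\R^n$, and let $K$ be a compact convex set with nonempty interior. By Brenier's theorem \cite{Br}, there is a convex function whose gradient pushes $\rho\,dy$ forward to the normalized Lebesgue measure of $K$. By McCann's theorem \cite[Theorem 4.4]{Mc}, any such function $\varphi$ satisfies
\begin{equation}\label{MA}
\det D^2\varphi=|K|\,\rho\qquad\hbox{a.e. on }\{\rho>0\},
\end{equation}
where $D^2\varphi$ is the density of the absolutely continuous part of the Hessian measure. We use these results in the following form.

\begin{lem}\label{l1}
There are smooth convex functions $\varphi_j:\R^n\to\R$, each with bounded Hessian, such that $\nabla\varphi_j\in K$ everywhere and $\liminf_j\det D^2\varphi_j\ge|K|\rho$ almost everywhere.
\end{lem}

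\noindent{\it Proof of lemma \ref{l1}:}\\
Let $\varphi_0$ be given by Brenier's theorem and let $\varphi_0^*$ be its Legendre transform. The function
$$\varphi(y)=\sup_{\xi\in K}\left(\xi\cdot y-\varphi_0^*(\xi)\right)$$
is finite and convex on $\R^n$, and its subgradients lie in $K$. At a point where $\nabla\varphi_0(y)$ exists and belongs to $K$, the supremum is attained at $\xi=\nabla\varphi_0(y)$. Hence $\nabla\varphi=\nabla\varphi_0$ a.e. on $\{\rho>0\}$, and $\varphi$ satisfies \eqref{MA}.

Let $\varphi_j$ be the standard mollifications of $\varphi$. They are convex, their gradients lie in $K$, and their Hessians are bounded because $\nabla\varphi$ is bounded. By the differentiation theorem for measures, $D^2\varphi_j\to D^2\varphi$ almost everywhere.\hfill$\square$

\section{Proof of theorem \ref{t1}}

We begin with an example. On the Riemann sphere, with $z=e^{t+i\theta}$, let
\begin{equation}\label{ex}
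u=\frac1{2\pi}\ln|z|=\frac t{2\pi},\qquad v=\frac1{2\pi}\ln\left|\frac{z-1}{z+1}\right|=\frac1{4\pi}\ln\frac{\cosh t-\cos\theta}{\cosh t+\cos\theta}.
\end{equation}
Then $\|\Delta u\|=\|\Delta v\|=2$, and the energy of $(u,v)$ diverges at the four poles. Near a pole, however, the map runs along a line and sweeps out almost no area. Indeed, for $t\neq0$ the total variation of $v(t,\cdot)$ is $\frac2\pi\ln\coth\frac{|t|}2$, so that
\begin{equation}\label{half}
\int|du\wedge dv|=\frac2{\pi^2}\int_0^\infty\ln\coth\frac t2\,dt=\frac12 .
\end{equation}
In the plane one could now treat general data by superposition. This is impossible for the $n$-Laplacian, and we work in the target instead. Here is the local form of the estimate.

\begin{prop}\label{p1}
Let $u\in W^{1,n}_{loc}(M,\R^m)$ satisfy \eqref{sys} and \eqref{ell}, and let $\eta\ge0$ be a Lipschitz function with compact support. Then
\begin{equation}\label{loc}
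\left(\int_{\{\eta\ge1\}}Ju\right)^{\frac{n-1}n}\le C_0\int_M\left(\eta|f|+L|du|^{n-1}|d\eta|\right),
\end{equation}
where $C_0$ depends only on $n$ and $m$.
\end{prop}

\noindent{\it Proof of proposition \ref{p1}:}\\
Let $\mu$ be the integral on the right-hand side of \eqref{loc} and let $E=\{\eta\ge1\}$. We choose $n$ of the $m$ indices, and denote by $v$ and $f'$ the corresponding components of $u$ and $f$. Let $N$ be as in \eqref{area}.

\medskip
\noindent{\bf Step 1: Testing with the gradient of a convex function.}

Let $\varphi:\R^n\to\R$ be smooth and convex, with bounded Hessian and $|\nabla\varphi|\le1$. The map $\eta\,\nabla\varphi(v)$ is bounded, has compact support and belongs to $W^{1,n}$. We use it as a test function in the equations for $v$. With $S=dv^{T}D^2\varphi(v)\,dv$, which is a nonnegative symmetric endomorphism of $TM$, we get
\begin{equation}\label{test}
\int_M\eta\,\tr(aS)=\int_M\eta\,f'\cdot\nabla\varphi(v)-\sum_{i=1}^n\int_M\partial_i\varphi(v)\;a\nabla v^i\cdot\nabla\eta\le\mu .
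\end{equation}
By \eqref{ell} and the arithmetic-geometric mean inequality,
$$\tr(aS)\ge|du|^{n-2}\tr S\ge n\,|du|^{n-2}(Jv)^{\frac2n}\left(\det D^2\varphi(v)\right)^{\frac1n}.$$
By \eqref{had} we have $|du|\ge|dv|\ge\sqrt n\,(Jv)^{1/n}$. Since $n\ge2$, it follows that
\begin{equation}\label{point}
\tr(aS)\ge n^{\frac n2}\,Jv\,\left(\det D^2\varphi(v)\right)^{\frac1n}.
\end{equation}
The Jacobian appears here with the exponent one, so we can apply the area formula. We obtain
\begin{equation}\label{target}
n^{\frac n2}\int_{\R^n}N\,\left(\det D^2\varphi\right)^{\frac1n}dy\le\mu .
\end{equation}

\noindent{\bf Step 2: Estimate of the multiplicity.}

We apply \eqref{target} to the functions of lemma \ref{l1}, with $K$ the closed unit ball. Fatou's lemma gives
$$n^{\frac n2}\omega_n^{\frac1n}\int_{\R^n}N\rho^{\frac1n}\,dy\le\mu .$$
Here $\rho^{1/n}$ is an arbitrary bounded nonnegative function with compact support and unit $L^n$-norm. By duality,
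$$\|N\|_{L^{n'}(\R^n)}\le n^{-\frac n2}\omega_n^{-\frac1n}\mu .$$

\noindent{\bf Step 3: Integrality.}

The function $N$ takes its values in $\{0,1,2,\dots,\infty\}$, hence $N\le N^{n'}$. Therefore
$$\int_EJv=\int_{\R^n}N\,dy\le\int_{\R^n}N^{n'}dy\le\left(n^{-\frac n2}\omega_n^{-\frac1n}\mu\right)^{n'}.$$
By the Cauchy--Binet formula, $Ju$ is at most the sum of the $Jv$ over the $\binom mn$ choices of indices. This proves \eqref{loc}.\hfill$\square$

\medskip
\noindent{\it Proof of theorem \ref{t1}:}\\
Inequality \eqref{vol} is proposition \ref{p1} with $\eta=1$.

To prove \eqref{surf}, we may assume that $\Sigma$ is connected and that $u$ and $v$ are not constant. Suppose first that they are smooth, and normalize them by $\|\Delta u\|=\|\Delta v\|=1$. We repeat the proof above for the map $(u,v)$, with $\eta=1$, $a=\mathrm{Id}$ and $K=[-1,1]^2$. The middle term of \eqref{test} is at most $2$, and $|K|=4$, so we get $4\|N\|_{L^2}\le2$. A smooth map from a closed surface to $\R^2$ has degree zero modulo two, hence $N$ is even almost everywhere. Thus
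$$\int_\Sigma|du\wedge dv|=\int_{\R^2}N\le\frac12\int_{\R^2}N^2\le\frac18 .$$
In general we regularize $u$ and $v$ by the heat flow, which does not increase $\|\Delta u\|$ and $\|\Delta v\|$. The Green operator is compact from measures to $W^{1,1}$, so the gradients converge almost everywhere along a subsequence. We conclude by Fatou's lemma.

By \eqref{half}, the example \eqref{ex} gives equality on the sphere. After a M\"obius transformation, its poles $p_1,\dots,p_4$ lie in $\mathbb C$. On an arbitrary $\Sigma$, we put the same Dirac masses at the points $\delta p_1,\dots,\delta p_4$ of a conformal chart. As $\delta\to0$, the gradients of the two potentials, dilated by $\delta^{-1}$, converge almost everywhere to those of the example. Fatou's lemma shows that $\frac18$ cannot be improved.\hfill$\blacksquare$

\section{Regularity of $H$-systems with bounded mean curvature}

In this section $\Omega\subset\R^n$ is open, and $u\in W^{1,n}(\Omega,\R^m)$ satisfies \eqref{sys} and \eqref{ell} with
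\begin{equation}\label{growth}
|f|\le\Lambda\,Ju\qquad\hbox{a.e.}
\end{equation}
for some constant $\Lambda>0$. A solution of \eqref{H} satisfies these conditions with $m=n+1$, $L=1$ and any $\Lambda\ge n^{n/2}\sup|H|$.

\begin{thm}\label{t3}
There are constants $\eps_0,\alpha,\beta\in(0,1)$ and $C$, depending only on $n$, $m$ and $L$, with the following property. If $B_R\subset\Omega$ and
\begin{equation}\label{small}
\Lambda\,\|du\|_{L^n(B_R)}\le\eps_0,
\end{equation}
then
\begin{equation}\label{holder}
R^\alpha[u]_{C^{0,\alpha}(B_{R/2})}\le C\|du\|_{L^n(B_R)}.
\end{equation}
If moreover $a=|du|^{n-2}\,\mathrm{Id}$, then
\begin{equation}\label{c1}
R\,\|du\|_{L^\infty(B_{R/8})}+R^{1+\beta}[du]_{C^{0,\beta}(B_{R/8})}\le C\|du\|_{L^n(B_R)}.
\end{equation}
\end{thm}

\noindent{\it Proof of theorem \ref{t3}:}\\
All constants depend only on $n$, $m$ and $L$.

\medskip
\noindent{\bf Step 1: A subcritical bound for the Jacobian.}

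We claim that, if $\eps_0$ is small enough, then for every ball $B_{2\rho}(y)\subset B_R$,
\begin{equation}\label{rev}
(Ju)_{B_\rho(y)}\le C\left((|du|^{n-1})_{B_{2\rho}(y)}\right)^{n'}.
\end{equation}
Let
$$V(s)=\int_{B_s(y)}Ju,\qquad b(s)=\int_{\partial B_s(y)}|du|^{n-1},$$
and let $s\in(\rho,2\rho)$ be a Lebesgue point of $b$. We apply proposition \ref{p1} with the function $\eta$ which equals $1$ on $B_s(y)$, vanishes outside $B_{s+\delta}(y)$, and is affine in $|x-y|$ in between. Letting $\delta\to0$, we get
\begin{equation}\label{iso}
V(s)^{\frac{n-1}n}\le C_0\Lambda V(s)+C_0L\,b(s).
\end{equation}
By \eqref{had} and \eqref{small}, $V(s)$ is finite and $\Lambda V(s)^{1/n}\le\eps_0$. If $C_0\eps_0\le\frac12$, the first term on the right is absorbed, and
$$V(\rho)\le V(s)\le\left(2C_0L\,b(s)\right)^{n'}.$$
We can choose $s$ such that $b(s)\le\rho^{-1}\int_{B_{2\rho}(y)}|du|^{n-1}$. This gives \eqref{rev}.

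\medskip
\noindent{\bf Step 2: The Jacobian can be integrated against $u$.}

Let $B_{10r}(x_0)\subset B_R$. In this step and the next one, balls without a specified centre are centred at $x_0$, and $e=\|du\|_{L^n(B_{10r})}$. We claim that
\begin{equation}\label{pair}
\int_{B_{2r}}Ju\;|u-(u)_{B_{2r}}|\le C\,e^{n+1}.
\end{equation}
We may assume $e>0$. For almost every $x\in B_{2r}$ we have, see \cite[Lemma 7.16]{GT},
$$|u(x)-(u)_{B_{2r}}|\le C\int_{B_{2r}}\frac{|du(y)|}{|x-y|^{n-1}}\,dy .$$
By Tonelli's theorem, the left-hand side of \eqref{pair} is at most
$$C\int_{B_{2r}}|du(y)|\,I(y)\,dy,\qquad\hbox{where}\quad I(y)=\int_{B_{2r}}\frac{Ju(x)}{|x-y|^{n-1}}\,dx .$$
We estimate $I$ by Hedberg's splitting \cite{He}. Let $\mathcal M\geq0$ be such that $\mathcal M^{n-1}$ is the Hardy--Littlewood maximal function of $|du|^{n-1}{\bf 1}_{B_{10r}}$. The maximal theorem in $L^{n'}$ gives
\begin{equation}\label{max}
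\|\mathcal M\|_{L^n(\R^n)}\le Ce .
\end{equation}
This is where we need the exponent of $|du|$ in \eqref{rev} to be smaller than $n$.

Let $y\in B_{2r}$ and $\rho_j=2^{2-j}r$ for $j\ge0$. Then $B_{2r}\subset B_{\rho_0}(y)$ and $B_{2\rho_j}(y)\subset B_{10r}$. From \eqref{rev}, the definition of $\mathcal M$ and H\"older's inequality, we get
$$I(y)\le C\sum_{j\ge0}\rho_j\,(Ju)_{B_{\rho_j}(y)}\le C\sum_{j\ge0}\rho_j\min\left\{\mathcal M(y),\frac e{\rho_j}\right\}^n .$$
We split the sum at $\rho_j=e/\mathcal M(y)$. Since $n\ge2$, both parts are geometric series, and
$$I(y)\le C\,e\,\mathcal M(y)^{n-1}.$$
Now \eqref{pair} follows from H\"older's inequality and \eqref{max}.

\medskip
\noindent{\bf Step 3: Decay of the energy.}

Let $A=B_{2r}\setminus B_r$, $w=u-(u)_A$ and $E(s)=\int_{B_s}|du|^n$. By Poincar\'e's inequality, $|(u)_A-(u)_{B_{2r}}|\le Ce$. Hence \eqref{had}, \eqref{growth} and \eqref{pair} give
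\begin{equation}\label{fw}
\int_{B_{2r}}|f|\,|w|\le C_2\Lambda e^{n+1}\le C_2\,\eps_0\,E(10r).
\end{equation}
Let $\zeta$ be a cut-off function with support in $B_{2r}$, equal to $1$ on $B_r$, with $0\le\zeta\le1$ and $|d\zeta|\le2/r$. The map $\zeta w$ may be unbounded, but it is an admissible test function. Indeed the componentwise truncations of $w$ converge to $w$ in $W^{1,n}$, and \eqref{fw} allows us to use dominated convergence on the right-hand side. Using \eqref{ell}, and then the inequalities of H\"older and Poincar\'e on $A$, we get
$$E(r)\le\frac{2L}r\int_A|du|^{n-1}|w|+\int_{B_{2r}}|f||w|\le C_1\left(E(2r)-E(r)\right)+C_2\,\eps_0\,E(10r).$$
We fix $\eps_0$ such that also $C_2\eps_0\le\frac12$. Adding $C_1E(r)$ to both sides, we obtain
$$E(r)\le\vartheta\,E(10r),\qquad\vartheta=\frac{C_1+\frac12}{C_1+1}<1 .$$
By iteration there is $\alpha\in(0,1)$ such that, for all $x_0$ in the ball $B_{R/2}$ of the statement and all $r\le R/2$,
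$$\int_{B_r(x_0)}|du|^n\le C\left(\frac rR\right)^{n\alpha}\int_{B_R}|du|^n .$$
Morrey's Dirichlet growth theorem gives \eqref{holder}.

\medskip
\noindent{\bf Step 4: Continuity of the gradient.}

Let now $a=|du|^{n-2}\,\mathrm{Id}$. This step is a classical comparison argument, see for instance \cite{HL}. We recall it to show that it uses no regularity of $H$.

After a dilation, $R=1$. Multiplying $u$ by $\lambda>0$ replaces $\Lambda$ by $\Lambda/\lambda$, so we may assume that $\|du\|_{L^n(B_1)}=1$ and $\Lambda\le1$. Let $x_0\in B_{1/4}$ and $r\le\frac14$. Balls are again centred at $x_0$, and $E$ is as in step 3. Let $h$ be the minimizer of $\int_{B_r}|dh|^n$ in $u+W^{1,n}_0(B_r,\R^m)$. By Uhlenbeck's theorem \cite{Uh}, there is $\gamma\in(0,1)$ such that for $\rho\le r/2$,
\begin{equation}\label{uhl}
\sup_{B_{r/2}}|dh|^n\le C\,\frac{E(r)}{r^n},\qquad\Big(\osc_{B_\rho}dh\Big)^n\le C\left(\frac\rho r\right)^{n\gamma}\frac{E(r)}{r^n}.
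\end{equation}
By truncation and uniqueness of the minimizer, each component of $h$ lies between the infimum and the supremum on $B_r$ of the same component of $u$. So $|u-h|\le Cr^\alpha$ by \eqref{holder}. We test the equations of $u$ and $h$ with $u-h$. Since $(|P|^{n-2}P-|Q|^{n-2}Q)\cdot(P-Q)\ge c\,|P-Q|^n$, we get
\begin{equation}\label{comp}
\int_{B_r}|du-dh|^n\le C\int_{B_r}|f|\,|u-h|\le Cr^\alpha E(r).
\end{equation}
It follows that $E(\rho)\le C\left((\rho/r)^n+r^\alpha\right)E(r)$ for all $\rho\le r$. Given $\delta\in(0,1)$, we fix $\tau\in(0,1)$ with $2C\tau^\delta\le1$. Then $E(\tau r)\le\tau^{n-\delta}E(r)$ as soon as $r^\alpha\le\tau^n$, and so $E(r)\le C_\delta r^{n-\delta}$. Using \eqref{uhl} and \eqref{comp} once more, we get for $\rho\le r/2$
$$\frac1{\rho^n}\int_{B_\rho}|du-(du)_{B_\rho}|^n\le C_\delta\left[\left(\frac\rho r\right)^{n\gamma}+\left(\frac r\rho\right)^nr^\alpha\right]r^{-\delta}.$$
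We take $\delta=\alpha\gamma/4$ and, for small $r$, $\rho=r^{1+\frac\alpha{2n}}$. The right-hand side is then at most $Cr^{\alpha\gamma/4}$, which is a constant times a positive power of $\rho$. Campanato's characterization of H\"older spaces gives \eqref{c1}.\hfill$\blacksquare$

\medskip
\noindent{\it Proof of theorem \ref{t2}:}\\
Since $|du|^n$ is integrable, \eqref{small} holds on all sufficiently small balls contained in $\Omega$. The interior statement follows from theorem \ref{t3}.

At the boundary we argue as in dimension two, see \cite{Qi,MuS}. Let $x\in\Omega$ be at a small distance $d$ from $\partial\Omega$, and let $x'\in\partial\Omega$ be a nearest point. By \eqref{holder},
$$|u(x)-(u)_{B_{d/2}(x)}|\le C\|du\|_{L^n(B_d(x))}.$$
We flatten the boundary near $x'$ by a bi-Lipschitz map. The Poincar\'e and trace inequalities on a half-ball give
$$|(u)_{B_{d/2}(x)}-(u)_{\partial\Omega\cap B_d(x')}|\le C\|du\|_{L^n(\Omega\cap B_{Cd}(x'))},$$
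where $C$ now depends also on $\Omega$, but not on $d$. Both right-hand sides tend to zero with $d$, uniformly in $x$. The trace being continuous, $u(x)$ tends to its value at $x_*$ when $x\to x_*\in\partial\Omega$.\hfill$\blacksquare$

\section{Compactness and estimates on degenerating domains}

We end with some consequences for maps $u\in W^{1,n}$ with values in $\R^m$ such that
\begin{equation}\label{ineq}
\Delta_nu\in L^1\qquad\hbox{and}\qquad|\Delta_nu|\le\Lambda\,Ju .
\end{equation}
On a fixed domain, weak solutions are compact away from finitely many points.

\begin{thm}\label{t4}
Let $\Omega\subset\R^n$ be open and let $u_k$ be a bounded sequence in $W^{1,n}(\Omega,\R^m)$ satisfying \eqref{ineq} with a fixed $\Lambda$. Then there is a finite set $Z$ such that a subsequence converges in $C^1_{loc}(\Omega\setminus Z)$. The limit satisfies \eqref{ineq} on the whole of $\Omega$ and belongs to $C^{1,\beta}_{loc}(\Omega)$.
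\end{thm}

\noindent{\it Proof of theorem \ref{t4}:}\\
Along a subsequence, $u_k$ converges weakly to a map $u$, and $|du_k|^n\,dx$ converges weakly to a finite measure. Let $Z$ be the set of its atoms of mass at least $(\eps_0/\Lambda)^n$. Every other point is the centre of a ball on which \eqref{small} holds for large $k$. By \eqref{c1}, $u_k\to u$ in $C^1_{loc}(\Omega\setminus Z)$, and \eqref{ineq} passes to the limit on $\Omega\setminus Z$. Since $Ju\in L^1(\Omega)$ and points have zero $n$-capacity, \eqref{ineq} holds on $\Omega$. Theorem \ref{t3} then applies to $u$.\hfill$\blacksquare$

\medskip
The next two estimates do not deteriorate when the domain degenerates. For $n=2$ and $Y=S^1$, the second one applies to the collars of a degenerating sequence of Riemann surfaces. It says that a collar without bubbles carries no area in the limit, whatever its length.

\begin{thm}\label{t5}
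\begin{enumerate}
\item[i)] There is $c>0$, depending only on $n$ and $m$, such that every nonconstant solution of \eqref{ineq} on a closed connected $n$-manifold $M$ satisfies $\Lambda^n\int_MJu\ge c$.
\item[ii)] Let $Y$ be a closed Riemannian $(n-1)$-manifold. There are $\eps_1>0$ and $C$, depending only on $n$, $m$ and an upper bound for the volume $|Y|$, with the following property. Let $T\ge3$ be an integer and let $u$ solve \eqref{ineq} on $Y\times(0,T)$. If
$$\|du\|_{L^n(Y\times(j,j+1))}\le\delta\quad\hbox{for }j=0,\dots,T-1,\qquad\hbox{and}\qquad\Lambda\delta\le\eps_1,$$
then $\int_{Y\times(1,T-1)}Ju\le C\delta^n$.
\end{enumerate}
\end{thm}

\noindent{\it Proof of theorem \ref{t5}:}\\
i) Let $V=\int_MJu$. If $V=0$, then $\Delta_nu=0$, and testing with $u$ shows that $u$ is constant. Otherwise \eqref{vol} gives $V\le C(\Lambda V)^{n'}$, that is $\Lambda^nV\ge C^{1-n}$.

\smallskip
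\noindent ii) Let $b(t)=\int_{Y\times\{t\}}|du|^{n-1}$. By H\"older's inequality, there are Lebesgue points $t_j\in(j,j+1)$ of $b$ with $b(t_j)\le|Y|^{1/n}\delta^{n-1}$. Let $V_j=\int_{Y\times(t_0,t_j)}Ju$. As in \eqref{iso}, proposition \ref{p1} gives
\begin{equation}\label{neck}
V_j^{\frac{n-1}n}\le C_0\Lambda V_j+2C_0|Y|^{\frac1n}\delta^{n-1}.
\end{equation}
Let $C=(4C_0|Y|^{1/n})^{n'}$ and choose $\eps_1$ such that $C_0(C+2)^{1/n}\eps_1\le\frac12$. We have $V_0=0$. If $V_{j-1}\le C\delta^n$, then $V_j\le(C+2)\delta^n$ by \eqref{had}. The first term on the right of \eqref{neck} is then absorbed, and we get $V_j\le C\delta^n$. The result follows by induction.\hfill$\blacksquare$

\medskip
\noindent{\bf Remark:} Our argument does not prove the continuity of weakly $n$-harmonic maps into an arbitrary closed manifold. Their equation has the right-hand side $|du|^{n-2}A(u)(du,du)$, which need not vanish where $du$ has rank less than $n$, so \eqref{growth} fails. It would be interesting to know whether proposition \ref{p1} has an analogue for the $2\times2$ minors of $du$, since these control the curvature of the pulled-back connection.

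\begin{thebibliography}{99}
\small

\bibitem{Al} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).

\bibitem{Be} F. Bethuel, Un r\'esultat de r\'egularit\'e pour les solutions de l'\'equation des surfaces \`a courbure moyenne prescrite, C. R. Acad. Sci. Paris 314 (1992).

\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, Comm. Pure Appl. Math. 44 (1991).

\bibitem{Ca} P. Castillon, Submanifolds, isoperimetric inequalities and optimal transportation, J. Funct. Anal. 259 (2010).

\bibitem{DP} G. De Philippis and A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, arXiv preprint.

\bibitem{DF} F. Duzaar and M. Fuchs, Einige Bemerkungen \"uber die Regularit\"at von station\"aren Punkten gewisser geometrischer Variationsintegrale, Math. Nachr. 152 (1991).

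\bibitem{Fe} H. Federer, Geometric measure theory, Springer, 1969.

\bibitem{FKLV} N. Fusco, J. Kristensen, C. Leone and A. Verde, On the regularity of weak solutions to $H$-systems, Rend. Lincei Mat. Appl. 30 (2019).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential equations of second order, second edition, Springer, 1983.

\bibitem{HL} R. Hardt and F.-H. Lin, Mappings minimizing the $L^p$ norm of the gradient, Comm. Pure Appl. Math. 40 (1987).

\bibitem{He} L. I. Hedberg, On certain convolution inequalities, Proc. Amer. Math. Soc. 36 (1972).

\bibitem{Ko} S. Kolasi\'nski, Regularity of weak solutions of $n$-dimensional $H$-systems, Differential Integral Equations 23 (2010).

\bibitem{Kr} I. Krichever, Amoebas, Ronkin function and Monge--Amp\`ere measures of algebraic curves with marked points, Amer. Math. Soc. Transl. Ser. 2, 234 (2014).

\bibitem{LR} P. Laurain and T. Rivi\`ere, Optimal estimate for the gradient of Green's function on degenerating surfaces and applications, arXiv preprint (2013).

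\bibitem{MS} D. Martino and A. Schikorra, Regularizing properties of $n$-Laplace systems with antisymmetric potentials in Lorentz spaces, Math. Ann. (2024).

\bibitem{Mc} R. J. McCann, A convexity principle for interacting gases, Adv. Math. 128 (1997).

\bibitem{MiS} J. H. Michael and L. M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. 26 (1973).

\bibitem{MPS} M. Mi\'skiewicz, B. Petraszczuk and P. Strzelecki, Regularity for solutions of $H$-systems and $n$-harmonic maps with $n/2$ square integrable derivatives, Nonlinear Anal. 232 (2023).

\bibitem{MY} L. Mou and P. Yang, Multiple solutions and regularity of $H$-systems, Indiana Univ. Math. J. 45 (1996).

\bibitem{MuS} F. M\"uller and A. Schikorra, Boundary regularity via Uhlenbeck--Rivi\`ere decomposition, Analysis 29 (2009).

\bibitem{PR} M. Passare and H. Rullg{\aa}rd, Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope, Duke Math. J. 121 (2004).

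\bibitem{Qi} J. Qing, Boundary regularity of weakly harmonic maps from surfaces, J. Funct. Anal. 114 (1993).

\bibitem{Ri} T. Rivi\`ere, Conservation laws for conformally invariant variational problems, Invent. Math. 168 (2007).

\bibitem{SS} A. Schikorra and P. Strzelecki, Invitation to $H$-systems in higher dimensions: known results, new facts, and related open problems, EMS Surv. Math. Sci. 4 (2017).

\bibitem{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{Uh} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems, Acta Math. 138 (1977).

\bibitem{Wa} C. Wang, Regularity of high-dimensional $H$-systems, Nonlinear Anal. 38 (1999).

\bibitem{We} H. C. Wente, An existence theorem for surfaces of constant mean curvature, J. Math. Anal. Appl. 26 (1969).

\end{thebibliography}

\end{document}
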